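\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qn}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\D{\mathcal D}
\def\Diff{\mathrm{Diff}}
\def\dist{\mathrm{dist}}
\def\id{\mathrm{Id}}

\begin{document}

\title[Dynamical forcing in all dimensions]{Dynamical forcing in all dimensions: superrigid groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed connected manifold $M$ we construct a finitely generated simple group $\Gamma$ of diffeomorphisms of $M$ which is \emph{superrigid}: every smooth action of $\Gamma$ on a closed manifold, of any dimension, extends to a continuous action of the whole group $\Diff_0(M)$. The group $\Gamma$ can be chosen to contain any given countable subgroup of $\Diff_0(M)$.

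As applications, $\Diff_0(M)$ acts faithfully on a closed manifold as soon as its finitely generated subgroups do, and every smooth linear cocycle over an action of $\Gamma$ extends to $\Diff_0(M)$. For $M=S^1$, the relations of a finitely generated group can force an element to be the time $\theta$ map of a circle action on every closed manifold on which the group acts.
\end{abstract}

\maketitle

\section{Introduction}

A group which acts on one manifold acts on many. A group $\Gamma$ of diffeomorphisms of a closed manifold $M$ also acts on $M\times M$, on the projectivized tangent bundle of $M$, on compact quotients of jet bundles, and so on. These actions say nothing about $\Gamma$, since they are defined for all diffeomorphisms at once. The problem is to find out which other actions $\Gamma$ has.

Calegari \cite{Cal} proposed to turn this problem around: prescribe the dynamics, and look for a group whose relations \emph{force} it. He did this for rotation numbers of circle homeomorphisms, and ended by asking what changes when the actions are smooth. We show that in the smooth category forcing can be complete. On any closed manifold there is a finitely generated group whose relations exclude, in every dimension, all smooth actions except the unavoidable ones.

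\subsection{Statement of results}

Smooth means $C^\infty$. Throughout, $M$ is a closed connected manifold of dimension $n\ge1$, and $\Diff_0(M)$ is the identity component of its group of smooth diffeomorphisms, with the $C^\infty$ topology.

\begin{defn}
A subgroup $\Gamma<\Diff_0(M)$ is \emph{superrigid} if, for every closed manifold $N$, every homomorphism $\Gamma\to\Diff(N)$ is the restriction of a unique continuous homomorphism $\Diff_0(M)\to\Diff(N)$.
\end{defn}

\begin{thmA}
Every countable subgroup of $\Diff_0(M)$ is contained in a finitely generated simple superrigid subgroup.
\end{thmA}

This is an analogue of Margulis superrigidity, with diffeomorphism groups as both ambient group and target. Nothing is assumed about the dimension of $N$, about invariant measures, or about hyperbolicity. Compactness of $N$ is needed, since every finitely generated group acts freely and properly on a cover of a surface.

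In the corollaries, $\Gamma$ is any group given by Theorem A. The first says that one finitely generated subgroup decides where the whole diffeomorphism group can act.

\begin{corB}
For a closed manifold $N$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has a nontrivial smooth action on $N$;
\item every finitely generated subgroup of $\Diff_0(M)$ embeds in $\Diff(N)$;
\item $\Diff_0(M)$ embeds continuously in $\Diff(N)$.
\end{enumerate}
\end{corB}

The second is a cocycle superrigidity theorem, valid everywhere and without a compact error term.

\begin{corC}
Every smooth action of $\Gamma$ by automorphisms of a vector bundle over a closed manifold extends to a continuous action of $\Diff_0(M)$ by automorphisms of that bundle.
\end{corC}

The third lists some of the dynamics that $\Gamma$ forces.

\begin{corD}
Let $\rho$ be a nontrivial smooth action of $\Gamma$ on a closed connected manifold $N$.
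\begin{enumerate}
\item If $f\in\Gamma$ is the time $\theta$ map of a smooth flow, so is $\rho(f)$. If the flow on $M$ is an effective action of $\R/\Z$, so is the flow on $N$.
\item There is an equivariant map $\Sigma$ from $N$ to the finite subsets of $M$, with $1\le|\Sigma(x)|\le\dim N/\dim M$ for all $x$.
\item Some closed invariant subset of $N$ maps continuously and equivariantly onto $M$. In particular $h_{\rm top}(\rho(f))\ge h_{\rm top}(f)$ for all $f\in\Gamma$.
\item There is no invariant Borel probability measure on $N$.
\end{enumerate}
\end{corD}

In \S2 we build $\Gamma$ around a countable group $\Delta$. In \S3 we show that in any action of $\Delta$, each point of $N$ is affected only by what happens near a bounded number of points of $M$. In \S4 we use this to prove that the action is continuous for the topology which $\Delta$ inherits from $\Diff_0(M)$, and then we pass to $\Gamma$.

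\subsection{Earlier work}

The closest result is the theorem of Hurtado \cite{Hur} that every abstract homomorphism $\Diff_0(M)\to\Diff(N)$ is continuous. Chen and Mann \cite{CM} describe the orbits of such actions in terms of jet bundles over configuration spaces. Hurtado applies a distortion theorem of Militon \cite{Mil} to a sequence that would witness discontinuity, so the finitely generated subgroups in his proof depend on the homomorphism. Here the subgroup is chosen first. Theorem A implies Hurtado's theorem, since $\Gamma$ may contain any given sequence, and the proof does not use it.

For finitely generated groups, the classification results we know restrict the dimension or assume additional structure. On the circle, Mann and Wolff \cite{MW} construct groups whose faithful smooth actions are all conjugate, and they propose higher dimensions as a problem. Kim and Koberda \cite{KK} construct groups of prescribed critical regularity in dimension one, and ask in \cite{KKbook} how far diffeomorphism groups are distinguished by their finitely generated subgroups. Escayola and Nyberg-Brodda \cite{EN} have recently obtained prescribed critical regularity in every dimension. For higher rank lattices, the Zimmer program has produced classifications in and just above the least possible dimension; see \cite{BFH,BRW,RW,LeeM}. We know of no earlier infinite finitely generated group of diffeomorphisms for which the smooth actions in all dimensions have been accounted for.

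Several ideas are borrowed. The encoding of countably many diffeomorphisms in one goes back to \cite{NN} and \cite{CF}. Le Roux and Mann \cite{LM} used it to put countable subgroups of $\Diff_0(M)$ in finitely generated ones. Proposition~\ref{wreath} is a quantitative form of Gruenberg's argument \cite{Gru} that a wreath product with non-abelian base is not residually finite. The commutator estimate in \S3.3 is in the tradition of Zassenhaus, Thurston \cite{Th1} and Ghys \cite{Ghys}. The passage from locality to continuity in \S4 is modelled on Peetre's theorem \cite{Pee}.

\section{A finitely generated simple group of diffeomorphisms}

\subsection{Standard estimates}

Let $N$ be a closed Riemannian manifold, possibly $M$ itself. Fix an embedding $\iota$ of $N$ in a Euclidean space, and smooth metrics on the jet bundles $J^k(N,\R)$. Write $|\cdot|_k$ for $C^k$ norms of functions and vector fields, and $\exp V$ for the time one map of a vector field $V$.

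For $g\in\Diff(N)$, let $\|g\|_k$ be the largest norm of the linear maps induced by $g$ and $g^{-1}$ between fibers of $J^k(N,\R)$. This quantity is submultiplicative. Let $e_k(g,x)$ be the norm of the $k$-jet of $\iota\circ g-\iota$ at $x$, and let $e_k(g)=\max_xe_k(g,x)$. We use the following consequences of the chain rule. The letter $C$ denotes constants which may change from line to line.

\begin{enumerate}
\item[(E1)] For $k\ge1$ we have $e_k(gh)\le e_k(g)\|h\|_k+e_k(h)$, and $\|g\|_k\le1+Ce_k(g)$ when $e_k(g)$ is small. Hence $e_k(g_1\cdots g_m)\le2\sum e_k(g_i)$ whenever this sum is below a constant depending only on $k$ and $N$.
\item[(E2)] We have $e_k(hgh^{-1},hx)\le C\|h\|_{k+1}^2\,e_k(g,x)$, where $C$ depends on $k$ and on an upper bound for $e_k(g,x)$. Indeed $\iota hgh^{-1}-\iota=(f\circ g-f)\circ h^{-1}$ with $f=\iota h$.
\item[(E3)] We have $e_k(\exp V)\le C|V|_k$, where $C$ depends on $k$ and on an upper bound for $|V|_k$.
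\item[(E4)] The products $(\exp(V/m)\exp(W/m))^m$ converge to $\exp(V+W)$. If $g$ is the time one map of a smooth time-dependent field $V_s$, the products $\exp(V_{(m-1)/m}/m)\cdots\exp(V_0/m)$ converge to $g$. In both cases the error is $O(1/m)$ in every $C^k$ norm, since each step has error $O(1/m^2)$.
\end{enumerate}

If $ata^{-1}=t^2$, then $t^m$ has word length $O(\log|m|)$ in $a$ and $t$. So a diffeomorphism $t$ which is conjugate to its square satisfies
\begin{equation}\label{poly}
\|t^m\|_k\le C|m|^{C}\qquad(m\ne0),
\end{equation}
with $C$ depending on $t$ and $k$.

\subsection{Affine subgroups}

Write $\D=\Diff_0(M)$. For $U\subset M$ open, $\D(U)$ is the group of time one maps of isotopies with compact support in $U$. It is simple when $U$ is connected (Thurston \cite{Th2}). It is generated by the groups $\D(U_i)$ for any open cover $\{U_i\}$ of $U$ (the fragmentation lemma). See \cite{Ban} for both facts. A \emph{chart} is an identification of an open subset of $M$ with $\R^n$, and a \emph{ball} is the set $\{|x|<1\}$ in some chart.

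The next lemma uses the flattening trick of Muller and Tsuboi \cite{Tsu}.

\begin{lem}\label{affine}
Given a chart, the group of maps $y\mapsto\lambda y+b$ with $\lambda>0$ and $b\in\R^n$ has a smooth action on $M$ supported in $\{|x|\le5\}$. On $\{|x|<5\}$ it is conjugate to the standard action on $\R^n$, by a radial diffeomorphism $x\mapsto y$ which is the identity on $\{|x|\le2\}$.
\end{lem}

\begin{proof}
Write $x=(5-r)\omega$ with $|\omega|=1$. For small $r>0$ put $y=\omega/u$, where $u=\exp(-e^{1/r})$. The map $y\mapsto\lambda y+b$ takes $(\omega,r)$ to
$$\Bigl(\frac{\lambda\omega+ub}{|\lambda\omega+ub|},\ \frac{r}{1+r\log(1+e^{-1/r}\log|\lambda\omega+ub|)}\Bigr).$$
The functions $u$ and $e^{-1/r}$ are flat at $r=0$. So the action extends smoothly by the identity.
\end{proof}

Let $B$ be the unit ball of a chart $U$, and let $t\in\D(U)$ act as $y\mapsto y+(3,0,\dots,0)$. We call $t$ the \emph{translation attached to $B$}. It is conjugate to $t^2$ in $\D(U)$. The sets $t^l\overline B$ are pairwise disjoint. They lie in $\{2\le|x|\le5\}$ for $l\ne0$, and they converge to a point as $l\to+\infty$.

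A ball is itself diffeomorphic to $\R^n$. So for any compact subset $K$ of a ball $B$, there is an element of $\D(B)$, conjugate there to its square, whose powers take $K$ to pairwise disjoint sets.

\subsection{The countable group $\Delta$}

We need a countable subgroup of $\D$ which is closed under all the constructions made below. The shortest way to get one is the L\"owenheim--Skolem theorem. Fix a countable elementary submodel $\mathcal L$ of $(H_\kappa,\in)$, for a large regular cardinal $\kappa$. Choose it to contain $M$ and an enumeration of the countable subgroup given in Theorem A. Call an object \emph{listed} if it belongs to $\mathcal L$. Besides the countability of $\mathcal L$, we use only this principle:

\begin{quote}
\emph{If there is an object with a property that refers only to finitely many listed objects, then there is a listed one.}
\end{quote}

Thus anything explicitly defined from listed objects is listed. Rational numbers are listed, and so are the terms of a listed sequence. A sequence of listed objects need not be listed. All auxiliary choices on $M$, such as charts, metrics and partitions of unity, are understood to be listed. The actions we study are chosen after $\mathcal L$, and are not assumed to be listed.

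Let $\Delta$ be the group of listed elements of $\D$, and put $\Delta_U=\Delta\cap\D(U)$ for $U$ open. The principle gives the following.

\begin{itemize}
\item The listed balls form a basis for the topology of $M$, and the listed vector fields are dense in the space of all vector fields.
\item If $U$ is listed and connected, $\Delta_U$ is simple and dense in $\D(U)$. In particular $\Delta$ is simple and dense in $\D$.
\item If an arbitrary open set $U$ is a union of listed balls $B_i$, the groups $\Delta_{B_i}$ generate $\Delta_U$. Indeed, the support of an isotopy lies in finitely many $B_i$, and their union is listed.
\end{itemize}

\subsection{The group $\Gamma$}

\begin{prop}\label{gamma}
There is a simple group $\Gamma$ with $\Delta<\Gamma<\D$, generated by finitely many elements $\gamma$ with the following property: for some finite set $P\subset M$ we have $\gamma\Delta_{M-P}\gamma^{-1}\subset\Delta$.
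\end{prop}

\begin{proof}
Cover $M$ by finitely many listed balls. We describe four generators for each such ball $B$. The first is the attached translation $t$. Let $B'=\{|x|<6\}$. The next two are listed elements $\tau,\sigma$ such that $B',\tau B',\tau^2B'$ are disjoint, $\sigma=\id$ on $B'$, and $\sigma=\tau$ on $\tau B'$. They are obtained by cutting off a long translation of the chart.

Let $V_1,V_2,\dots$ be all the listed vector fields with compact support in $B$, and put $a_j=\exp V_j$. Choose positive integers $m_j$ so large that
$$V=\sum_j m_j^{-1}(t^{2^j})_*V_j$$
converges in $C^\infty$, and put $A=\exp V$. The fourth generator is $\widehat A=A\cdot\tau A^{-1}\tau^{-1}$. Let $p$ be the limit of $t^lB$ as $l\to+\infty$. On a compact set missing $p$ and $\tau p$, the map $\widehat A$ agrees with the listed map obtained from a partial sum of the series. So all the generators have the stated property.

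Let $\Gamma$ be the group they generate. Put $\widehat A'=A\cdot\tau^2A^{-1}\tau^{-2}$. Then
\begin{equation}\label{ghost}
\widehat A'=\sigma\widehat A\sigma^{-1}=\widehat A\cdot\tau\widehat A\tau^{-1}.
\end{equation}
For $i\ne j$, the equation $2^l-2^i=2^{l'}-2^j$ holds only when both sides vanish. Hence $t^{-2^i}\widehat A^{m_i}t^{2^i}$ and $t^{-2^j}(\widehat A')^{m_j}t^{2^j}$ move no common point outside $B$. On $B$ they equal $a_i$ and $a_j$, so their commutator is $[a_i,a_j]$. These commutators generate a nontrivial normal subgroup of $\Delta_B$. So $\Gamma$ contains each $\Delta_B$, and therefore $\Delta$.

A nontrivial normal subgroup of $\Gamma$ contains some $g$ that moves a listed ball $B''$ off itself. It then contains $[[a,g],b]=[a,b]$ for all $a,b\in\Delta_{B''}$, and so it contains $\Delta$. In the quotient, \eqref{ghost} reads $\widehat A=\widehat A^2$. Thus the quotient is trivial.
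\end{proof}

\section{Forcing fixed points}

From here to the end of \S4.3 we fix a closed manifold $N$ of dimension $d\ge1$ and a homomorphism $\rho:\Delta\to\Diff(N)$. In this section we write $gx$ for $\rho(g)(x)$, and all norms refer to $N$. We often use that an $\epsilon$-separated subset of $N$ has at most $C\epsilon^{-d}$ points, for $\epsilon\le1$.

\subsection{Wreath products}

Say that a diffeomorphism $g$ is \emph{$R$-tame at $x$} if $\|Dg_y\|\le R$ and $\|(Dg_y)^{-1}\|\le R$ whenever $\dist(x,y)\le1/R$. For a complete flag $\xi$ in $T_xN$, let $\lambda_j(g,\xi)$ be the logarithm of the factor by which $Dg_x$ expands $\xi_j/\xi_{j-1}$. Each $\lambda_j$ is a continuous additive cocycle on the flag bundle.

\begin{lem}\label{tame}
Let $s_1,s_2,\dots$ belong to a finite subset of $\Diff(N)$, and put $g_k=s_k\cdots s_1$. Let $\xi$ be a flag at $x$ with $\lambda_j(g_k,\xi)=o(k)$ for every $j$. Then $g_L$ is $e^{o(L)}$-tame at $x$.
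\end{lem}

\begin{proof}
In orthonormal bases adapted to the flags $g_k\xi$, the derivatives of the $s_k$ along the orbit of $x$ are triangular matrices with bounded entries. Let $k\le L$. An entry of $D(g_k)_x$ is a sum of at most $(L+1)^d$ terms. Each term is a product of fewer than $d$ off-diagonal entries and at most $d$ runs of consecutive diagonal entries, and each run has size $e^{o(L)}$. The determinant of $D(g_k)_x$ is also $e^{o(L)}$ in absolute value, and so is its reciprocal. Hence some $R=e^{o(L)}\ge1$ bounds the norms of $D(g_k)_x$ and its inverse for all $k\le L$.

Use exponential charts centered at the points $g_kx$. Let $r=\epsilon/(LR^3)$ for a small constant $\epsilon$. We claim that for $|y|\le r$ and $k\le L$ we have $D(g_k)_y=D(g_k)_x(I+E)$ with $\|E\|\le1/2$. If this holds for all $i<k$, then $|g_iy|\le2Rr$ for those $i$. So the derivative of $s_{i+1}$ at $g_iy$ differs from its value at the origin by $O(Rr)$. Therefore $I+E$ is a product of $k$ matrices $I+O(R^3r)$, and the claim follows by induction.
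\end{proof}

\begin{prop}\label{wreath}
Let $X,Y,t\in\Delta$ each be conjugate to its square. Suppose that $H=\langle X,Y\rangle$ is solvable, and that the groups $t^iHt^{-i}$, $i\in\Z$, commute with one another. Then every nonempty compact set $K\subset N$ invariant under $G=\langle X,Y,t\rangle$ contains a fixed point of $[X,Y]$.
\end{prop}

\begin{proof}
Put $X_i=t^iXt^{-i}$. For $u\in\{0,1\}^L$ put
$$X^u=X_1^{u_1}\cdots X_L^{u_L}=t^L(X^{u_L}t^{-1})\cdots(X^{u_1}t^{-1}),$$
and define $Y_i$ and $Y^v$ in the same way.

We first find a point at which most of these maps are tame. The group $G$ is solvable, so it preserves a probability measure $\nu$ on the space of flags over $K$. Let $\mu$ be an ergodic component of $\nu$ for $\langle X,t\rangle$. Then $g\mapsto\int\lambda_j(g,\xi)\,d\mu(\xi)$ is a homomorphism on $\langle X,t\rangle$, and by \eqref{poly} it vanishes on $X$ and $t$.

Choose $u_1,u_2,\dots$ by tossing a fair coin. By Kakutani's random ergodic theorem \cite{Kak}, the resulting skew product over $\mu$ is ergodic. So for $\nu$-almost every $\xi$, the sequence $s_k=X^{u_k}t^{-1}$ almost surely satisfies the hypothesis of Lemma~\ref{tame}. The same is true for $Y$. Fix one flag which works for both, and let $x\in K$ be its base point. Using \eqref{poly} for $t^L$, we get numbers $R_L=e^{o(L)}$ such that $X^u$ is $R_L$-tame at $x$ for at least half of all $u\in\{0,1\}^L$. Call these words \emph{good}. We may assume the same for the maps $Y^v$.

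Let $\eta=(\log2)/3d$. Call two distinct good words $u,u'$ \emph{close} if $\dist(X^ux,X^{u'}x)\le e^{-\eta L}$. Let $I$ be the set of indices which are never the \emph{last} place where two close words differ. There are at least $2^{|I|-1}$ good words which agree outside $I$, and no two of them are close. Hence $2^{|I|-1}\le Ce^{d\eta L}$, and $|I|\le L/3+O(1)$. Argue in the same way for $Y$, using the \emph{first} place where two words differ.

For large $L$ we obtain an index $i$, a close pair $u,u'$ for $X$ which differs last at $i$, and a close pair $v,v'$ for $Y$ which differs first at $i$. We may assume $u_i=v_i=1$. Put
$$p=(X^{u'})^{-1}X^u,\qquad q=(Y^{v'})^{-1}Y^v.$$
Then $p$ is $X_i$ times factors of smaller index, and $q$ is $Y_i$ times factors of larger index. So $[p,q]=t^i[X,Y]t^{-i}$.

By tameness and closeness, each of $p^{\pm1},q^{\pm1}$ takes a point within $e^{-\eta L+o(L)}$ of $x$ to another such point. So $[p,q]$ moves $x$ by at most $e^{-\eta L+o(L)}$. By \eqref{poly}, the same bound holds for the displacement of $t^{-i}x\in K$ under $[X,Y]$. Now let $L\to\infty$ and use compactness.
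\end{proof}

\subsection{Fixed points of the groups $\Delta_B$}

\begin{thm}\label{fixed}
Let $B$ be a listed ball. Every nonempty compact $\Delta_B$-invariant subset of $N$ contains a fixed point of $\Delta_B$.
\end{thm}

\begin{proof}
Call a finitely generated subgroup $H<\Delta_B$ \emph{pinned} if it lies in a finitely generated $H^*<\Delta_B$ such that every nonempty compact $H^*$-invariant set contains a fixed point of $H$. Conjugates of pinned groups are pinned.

By \S2.2 we can choose nontrivial $X,Y,t\in\Delta_B$, each conjugate to its square, as follows. The powers of $Y$ take the support of $X$ to disjoint sets, and the powers of $t$ take the support of $\langle X,Y\rangle$ to disjoint sets. Then $\langle X,Y\rangle\cong\Z\wr\Z$. By Proposition~\ref{wreath}, the nontrivial group $\langle[X,Y]\rangle$ is pinned.

Suppose $H_0$ and $H_1$ are pinned. We show that $\langle H_0,H_1\rangle$ is pinned. Choose a new $t\in\Delta_B$, conjugate to its square, whose powers take the support of $\langle H_0^*,H_1^*\rangle$ to disjoint sets. Let $K$ be a nonempty compact set invariant under $\langle H_0^*,H_1^*,t\rangle$, and let $K_j$ be the set of fixed points of $H_j$ in $K$. For every binary word $v$,
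$$K_{v_0}\cap tK_{v_1}\cap\dots\cap t^{L}K_{v_{L}}\ne\emptyset.$$
This follows by induction on $L$: the intersection of all terms but the last is invariant under $t^LH_{v_L}^*t^{-L}$, so it contains a fixed point of $t^LH_{v_L}t^{-L}$.

If $K_0$ and $K_1$ were disjoint, then by \eqref{poly} we would get $2^{L+1}$ points which are $(CL^C)^{-1}$-separated. This is impossible for large $L$. So $K_0$ meets $K_1$, as required.

Since $\Delta_B$ is simple, each of its finitely generated subgroups lies in a pinned group. The theorem follows from the finite intersection property.
\end{proof}

\begin{lem}\label{flat}
If $\Delta_B$ fixes $x\in N$, then $e_k(g,x)=0$ for all $g\in\Delta_B$ and all $k$.
\end{lem}

\begin{proof}
Otherwise the simple group $\Delta_B$ acts faithfully on the finite-dimensional space of $k$-jets of functions at $x$, for some $k$. It contains infinitely many non-commuting pairs $a_i,b_i$, with different pairs supported in disjoint balls. The matrices of the $a_i$ are then linearly independent, as one sees by taking the Lie bracket of a relation with $b_j$. This is a contradiction.
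\end{proof}

\begin{defn}
The \emph{support} $\Sigma(x)\subset M$ of a point $x\in N$ is the complement of the union of the listed balls $B$ such that $\Delta_B$ fixes $x$.
\end{defn}

Clearly $\Sigma(gx)=g\Sigma(x)$ for $g\in\Delta$. By fragmentation and Lemma~\ref{flat},
\begin{equation}\label{local}
\text{every element of }\Delta_{M-\Sigma(x)}\text{ has the same infinite jet at $x$ as the identity.}
\end{equation}

\subsection{Supports are finite}

Theorem~\ref{fixed} gives some points with small support. To control all points, we show that a point which is almost fixed can be pushed away from the fixed set very quickly. For a finite set $S\subset\Delta$ put
$$\delta_S(x)=\max_{s\in S}\ \max\{e_0(s,x)^{1/2},\,e_1(s,x)\}.$$
This function is continuous. It vanishes exactly where $\langle S\rangle$ has a fixed point with trivial derivative. By (E2),
\begin{equation}\label{conj}
\delta_{hSh^{-1}}(hx)\le C\|h\|_2^2\,\delta_S(x),
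\end{equation}
where $C$ depends only on $S$.

\begin{lem}\label{repel}
Suppose $c\in\Delta$ conjugates $S$ into the commutator subgroup of $\langle S\rangle$. Then there is $C$ such that $\delta_S(x)\le C\,\delta_S(cx)^{3/2}$ for all $x\in N$.
\end{lem}

\begin{proof}
By \eqref{conj}, it suffices to prove $\delta_{\{w\}}\le C\delta_S^{3/2}$ for a fixed word $w=s_1\cdots s_m$ in $S^{\pm1}$ with all exponent sums zero. We may assume that $\delta=\delta_S(x)$ is small. Work in an exponential chart centered at $x$. Each letter $s$ has $s(0)=O(\delta^2)$ and $Ds_0-I=O(\delta)$. So for $y=O(\delta^2)$ we have $s(y)=y+s(0)+O(\delta^3)$ and $Ds_y=Ds_0+O(\delta^2)$. Therefore
$$w(0)=\sum_is_i(0)+O(\delta^3),\qquad Dw_0-I=\sum_i\bigl(D(s_i)_0-I\bigr)+O(\delta^2).$$
The same formulae for the word $ss^{-1}$ show that inverse letters cancel up to these errors. Hence $w(0)=O(\delta^3)$ and $Dw_0-I=O(\delta^2)$.
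\end{proof}

Thompson's group supplies such pairs $S,c$. For a compact interval $I\subset\R$ with dyadic endpoints, let $F_I$ be the group of piecewise linear homeomorphisms supported in $I$, with finitely many breakpoints, all dyadic, and with slopes powers of $2$. It is finitely generated, and $F_J\subset[F_I,F_I]$ when $J$ lies in the interior of $I$; see \cite{CFP}. Ghys and Sergiescu \cite{GS} proved that Thompson's circle group is topologically conjugate to a group of smooth diffeomorphisms. So $F_{[0,7]}$ is conjugate to a group of compactly supported smooth diffeomorphisms of $(0,1)$.

Let this group act on the radial coordinate of a listed ball $B$. We get an embedding $F_{[0,7]}<\Delta_B$. The subgroup $F_{[0,3]}$ lies in $\Delta_{B^-}$ for a smaller concentric listed ball $B^-$, which is disjoint from the support of $F_{[4,7]}$.

Put $I^-=[1,2]$ and $I^+=[5,6]$. Let $S^\pm$ be a finite generating set of $F_{I^\pm}$. Choose $c^-\in F_{[0,3]}$ and $c^+\in F_{[4,7]}$ so that $c^\pm$ takes $I^\pm$ into its interior. Then Lemma~\ref{repel} applies to $S^\pm,c^\pm$. Choose also $b_0,b_1\in F_{[1,7]}$ with
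$$b_0I^-=I^-,\quad b_0I^+=[5,5\tfrac14],\quad b_1I^-=[1,5\tfrac12],\quad b_1I^+=[5\tfrac34,6].$$
For $w\in\{0,1\}^m$ put $b_w=b_{w_1}\cdots b_{w_m}$. Both $b_0$ and $b_1$ take $I^+$ into itself, their inverses take $I^-$ into itself, and $b_1^{-1}b_0I^+\subset I^-$. Hence
\begin{equation}\label{order}
b_{w'}^{-1}b_w\ \text{ conjugates }F_{I^+}\text{ into }F_{I^-}\quad\text{whenever }w<w'\text{ lexicographically.}
\end{equation}

\begin{thm}\label{finite}
There is an integer $\ell$ such that $|\Sigma(x)|\le\ell$ for all $x\in N$.
\end{thm}

\begin{proof}
Let $\Lambda$ be a Lipschitz constant for $b_0^{-1}$ and $b_1^{-1}$ on $N$. Suppose that $\Sigma(x)$ meets $L$ disjoint listed balls $B_1,\dots,B_L$. We show that $2^L\le\Lambda^d$. Constants $C$ may depend on $x$ and on the balls.

Choose $h_i\in\Delta$ with $h_iB\subset B_i$. Conjugating by $h_i$ gives $S_i^\pm$, $c_i^\pm$, $b_{i,w}$ and $B_i^-$. Objects with different indices $i$ commute. Write $\delta_i^\pm=\delta_{S_i^\pm}$.

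\emph{Step 1. There is a point $z$ with $\delta_i^+(z)>0$ and $\delta_i^-(z)=0$ for all $i$.}
Let $\gamma=\prod_ic_i^+(c_i^-)^{-1}$. All but one of its factors commute with a given $S_i^\pm$. So Lemma~\ref{repel} and \eqref{conj} give $C_0\ge1$ such that, for all $y$ and $i$,
$$\delta_i^+(\gamma y)\ge C_0^{-1}\delta_i^+(y)^{2/3},\qquad\delta_i^-(\gamma y)\le C_0\,\delta_i^-(y)^{3/2}.$$

The simple group $\Delta_{B_i}$ does not fix $x$. So there is $g_i\in\Delta_{B_i}$ such that $S_i^+$ does not fix $g_ix$. Then no $S_i^+$ fixes $x'=g_1\cdots g_Lx$. The groups $\Delta_{B_i^-}$ commute with one another and with every $S_j^+$. Applying Theorem~\ref{fixed} to them in turn, we find a common fixed point in the closure of the orbit of $x'$ under their product. All the $\delta_i^-$ vanish there, by Lemma~\ref{flat}. So this orbit contains a point $y$ with $\delta_i^-(y)<(2C_0)^{-2}$ and $\delta_i^+(y)>0$ for all $i$.

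Along the sequence $\gamma^ky$, each $\delta_i^-$ tends to $0$, while each $\delta_i^+$ has lower limit at least $C_0^{-3}$. Let $z$ be a limit point.

\emph{Step 2. Counting.} For $\mathbf w=(w_1,\dots,w_L)$ with each $w_i\in\{0,1\}^m$, put
$$z_{\mathbf w}=\Bigl(\prod_ib_{i,w_i}(c_i^+)^m\Bigr)z.$$
Then $b_{i,w_i}^{-1}z_{\mathbf w}=(c_i^+)^mgz$, where $g$ commutes with $S_i^+$ and $\|g\|_2\le C^m$. By \eqref{conj}, $\delta_i^+(gz)\ge C^{-m}$. Applying Lemma~\ref{repel} $m$ times gives
$$\delta_i^+(b_{i,w_i}^{-1}z_{\mathbf w})\ge C^{-3}\,C^{-m(2/3)^m}\ge\epsilon,$$
with $\epsilon>0$ independent of $m$ and $\mathbf w$.

Now let $\mathbf w\ne\mathbf w'$. Exchanging them if necessary, we have $w_i<w_i'$ for some $i$. The point $b_{i,w_i'}^{-1}z_{\mathbf w'}$ is the image of $z$ under an element commuting with $S_i^-$, so $\delta_i^-$ vanishes there. By \eqref{order},
$$\delta_i^+(b_{i,w_i}^{-1}z_{\mathbf w'})=0.$$
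Since $\delta_i^+$ is uniformly continuous, $b_{i,w_i}^{-1}$ takes $z_{\mathbf w}$ and $z_{\mathbf w'}$ to points a definite distance apart. This map equals $h_ib_{w_i}^{-1}h_i^{-1}$, so it is $C\Lambda^m$-Lipschitz. The $2^{Lm}$ points $z_{\mathbf w}$ are therefore $C^{-1}\Lambda^{-m}$-separated. Hence $2^{Lm}\le C\Lambda^{dm}$ for all $m$, and $2^L\le\Lambda^d$.
\end{proof}

\section{Forcing continuity}

We now write $\rho$ explicitly. Norms of $g$ refer to $M$, and norms of $\rho(g)$ refer to $N$.

\subsection{Rapid sequences}

A sequence of diffeomorphisms $g_j$ is \emph{rapid} if $e_k(g_j)=O(j^{-p})$ for all $k$ and $p$. A sequence of vector fields $V_j$ is \emph{rapid} if $|V_j|_k=O(j^{-p})$ for all $k$ and $p$.

\begin{thm}\label{rapid}
If $(g_j)$ is a listed rapid sequence in $\D$, then $(\rho(g_j))$ is rapid.
\end{thm}

The idea is to place many copies of each $g_j$ in a single diffeomorphism $A$, separated by gaps. Seen from $N$, some copy must lie very near a gap, and at a gap $\rho(A)$ is infinitely tangent to the identity.

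\begin{proof}
We may replace finitely many $g_j$ by the identity. For $g$ which is $C^1$ close to the identity, let $g^{[s]}(p)$ be the point at time $s$ on the short geodesic from $p$ to $g(p)$. This is an isotopy supported in the support of $g$.

Let $\phi_1,\dots,\phi_m$ be a partition of unity subordinate to a cover by listed balls. Put $g_{(i)}(p)=g^{[\phi_1(p)+\dots+\phi_i(p)]}(p)$. Then $g$ is the product of the diffeomorphisms $g_{(i-1)}^{-1}g_{(i)}$, each supported in one ball. Applied to $(g_j)$, this gives finitely many listed rapid sequences. So we may assume that all the $g_j$ are supported in one listed ball $B$.

Let $t$ be the translation attached to $B$, and let $E$ be the closure of $\bigcup_{l\ne0}t^lB$. Then $E\subset\{2\le|x|\le5\}$. Choose listed radial diffeomorphisms $h_0,\dots,h_\ell$ which are the identity on $B$ and take $E$ to disjoint sets. They commute with the $g_j$. By Theorem~\ref{finite}, for every $y\in N$ there is $i$ such that $\Sigma(\rho(h_i)^{-1}y)$ misses $E$. So by (E2) it suffices to estimate $e_k(\rho(g_j),y)$ uniformly over the points $y$ with $\Sigma(y)\cap E=\emptyset$.

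For each $j$ let $r=\lceil\log_2j\rceil+1$. Take a de Bruijn word of order $r$, that is, a binary word of length $2^r+r-1$ whose $2^r$ subwords of length $r$ are all different. Concatenate these words for $j=1,2,\dots$ to get a listed sequence $\beta_1,\beta_2,\dots$. Write $j(l)$ for the number of the block containing position $l$, so that $l\le Cj(l)^2$. Define
$$A=\prod_{l\ge1}t^l\,g_{j(l)}^{\beta_l}\,t^{-l}.$$
The factors have disjoint supports. By \eqref{poly} and (E2) on $M$, they form a rapid sequence. Thus $A$ is a listed smooth diffeomorphism.

Let $A_l$ be the same product with the $l$th factor omitted. It is listed and supported in $t^lE$. After discarding finitely many more $g_j$, every $A_l$ is $C^1$ close to the identity. Hence $A_l\in\Delta_U$ for every open $U\supset t^lE$.

Fix $y$ with $\Sigma(y)\cap E=\emptyset$, and put $y_l=\rho(t^l)y$. Then $\Sigma(y_l)$ misses $t^lE$. By \eqref{local},
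\begin{equation}\label{slot}
\rho(A)\ \text{ and }\ \rho\bigl(t^lg_{j(l)}^{\beta_l}t^{-l}\bigr)\ \text{ have the same infinite jet at }y_l.
\end{equation}

Consider the $2^r$ positions where a subword of length $r$ of the $j$th block begins. Two of the corresponding points $y_l$ are within $C2^{-r/d}$ of each other. The two subwords differ at some offset $i<r$, and $\rho(t^i)$ is $Cr^C$-Lipschitz. So the $j$th block has positions $l,l'$ with $\beta_l=1$, $\beta_{l'}=0$ and
$$\dist(y_l,y_{l'})\le Cr^C2^{-r/d}\le Cj^{-1/(2d)}.$$

By \eqref{slot}, the fixed smooth map $\iota\circ\rho(A)-\iota$ vanishes to infinite order at $y_{l'}$. By Taylor's theorem, $e_k(\rho(A),y_l)=O(j^{-p})$ for all $k$ and $p$, uniformly in $y$. Now use \eqref{slot} at $y_l$, and conjugate by $\rho(t^{-l})$. By \eqref{poly} and (E2), this multiplies the bound by a power of $j$ that depends on $k$ but not on $p$. Hence $e_k(\rho(g_j),y)=O(j^{-p})$ for all $k$ and $p$.
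\end{proof}

\subsection{Flows}

\begin{lem}\label{flows}
For each listed vector field $V$ on $M$ there is a unique smooth vector field $\rho_*V$ on $N$ with $\rho(\exp sV)=\exp(s\rho_*V)$ for all $s\in\Z[1/2]$. Moreover:
\begin{enumerate}
\item $\rho_*(g_*V)=\rho(g)_*\rho_*V$ for $g\in\Delta$;
\item $\rho_*$ is additive;
\item $\rho_*$ takes listed rapid sequences to rapid sequences;
\item $\rho_*(\alpha V)=\alpha\rho_*V$ for listed $\alpha\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
The sequence $\exp(2^{-i}V)$ is listed and rapid. So by Theorem~\ref{rapid} the numbers $e_k(\rho(\exp2^{-i}V))$ are summable. A dyadic number in $[0,2^{-J}]$ is a sum of distinct powers $2^{-i}$ with $i\ge J$. By (E1), the homomorphism $s\mapsto\rho(\exp sV)$ is continuous on $\Z[1/2]$.

The group $\Diff(N)$ is Polish, so this homomorphism extends continuously to $\R$. By the theorem of Bochner and Montgomery \cite[Ch.~V]{MZ}, a continuous one-parameter group of smooth diffeomorphisms is a smooth flow. Its generator is $\rho_*V$. Uniqueness and (1) are clear.

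For (2), fix a dyadic $s$. By (E4), the listed sequence
$$\exp(-s(V+W))\bigl(\exp(2^{-j}sV)\exp(2^{-j}sW)\bigr)^{2^j}$$
is rapid. So its image under $\rho$ tends to the identity. By (E4) on $N$, we get $\exp(s\rho_*(V+W))=\exp(s(\rho_*V+\rho_*W))$.

For (3), let $(V_j)$ be listed and rapid. Enumerate the diffeomorphisms $\exp(2^{-i}V_j)$, $i\ge0$, $j\ge1$, in order of increasing $i+j$. By (E3) this is a listed rapid sequence. Hence $e_k(\rho(\exp2^{-i}V_j))=O((i+j)^{-p})$ for all $k$ and $p$. Let $\varphi_j^s$ be the flow of $W_j=\rho_*V_j$. Binary expansion of $s$ and (E1) give
$$\sup_{0\le s\le1}e_k(\varphi_j^s)=O(j^{-p})\quad\text{for all }k,p.$$
A flow preserves its generator, so
$$\iota\circ\varphi_j^1-\iota=\Bigl(\int_0^1D(\iota\circ\varphi_j^s)\,ds\Bigr)W_j.$$
The bundle map in parentheses tends in $C^k$ to the injective map $D\iota$. Thus $|W_j|_k\le Ce_k(\varphi_j^1)$ for large $j$, which proves (3).

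Statement (4) follows from (2) when $\alpha$ is rational. In general, apply (3) to $(\alpha-2^{-j}\lfloor2^j\alpha\rfloor)V$.
\end{proof}

\subsection{Fourier series and rescaling}

Only countably many sequences are listed, so Lemma~\ref{flows} does not yet say that $\rho_*$ is continuous. The missing uniformity comes from the affine group.

\begin{prop}\label{bounded}
For every $k$ there are $k'$ and $C$ such that $|\rho_*V|_k\le C|V|_{k'}$ for all listed vector fields $V$.
\end{prop}

\begin{proof}
Use the coordinates $y\in\R^n$ of Lemma~\ref{affine}. By a partition of unity, it suffices to treat fields supported in the cube $Q=[-1,1]^n$. Fix a function $\chi$ which equals $1$ on $Q$ and is supported in $(-2,2)^n$. Enumerate the fields
$$\chi(y)\cos(m\cdot y)\,\partial_i,\qquad\chi(y)\sin(m\cdot y)\,\partial_i\qquad(m\in\Z^n,\ 1\le i\le n)$$
as $\Phi_1,\Phi_2,\dots$, in order of increasing $|m|$. Then $|\Phi_\nu|_k\le C\nu^k$. Fourier expansion on $[-\pi,\pi]^n$ writes each field supported in $Q$ as
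$$V=\sum_\nu\alpha_\nu(V)\Phi_\nu,\qquad|\alpha_\nu(V)|\le C_p\,\nu^{-p}|V|_{np}\quad\text{for every }p.$$
If $V$ is listed, the tails of this series form a listed rapid sequence. So by Lemma~\ref{flows},
\begin{equation}\label{series}
\rho_*V=\sum_\nu\alpha_\nu(V)\,\rho_*\Phi_\nu.
\end{equation}
It therefore suffices to show that $|\rho_*\Phi_\nu|_k$ grows at most polynomially in $\nu$.

First let $\mathcal W$ be a listed countable family of fields supported in $Q$, bounded in every $C^k$ norm. We claim that $\rho_*\mathcal W$ is bounded in every $C^k$ norm. Put $\epsilon_\nu=\sup_{W\in\mathcal W}|\alpha_\nu(W)|$. Then $(\epsilon_\nu\Phi_\nu)$ is a listed rapid sequence. By Lemma~\ref{flows}, $\sum\epsilon_\nu|\rho_*\Phi_\nu|_k<\infty$, and the claim follows from \eqref{series}.

Now fix a smooth function $\psi$ supported in $Q$ with $\sum_{\mu\in\Z^n}\psi(y-\mu)=1$. Given $\nu$, choose $j$ with $\nu\le2^j<2\nu$. For $\mu\in\Z^n$ put
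$$g_{\nu,\mu}(y)=2^{-j}(y+\mu),\qquad W_{\nu,\mu}(y)=\psi(y)\,\Phi_\nu\bigl(2^{-j}(y+\mu)\bigr),$$
where fields are regarded as $\R^n$-valued functions. The $W_{\nu,\mu}$ form a single listed family, supported in $Q$ and bounded in every $C^k$ norm. By the claim, $|\rho_*W_{\nu,\mu}|_k$ is bounded independently of $\nu$ and $\mu$. Moreover
$$\Phi_\nu=2^j\sum_\mu(g_{\nu,\mu})_*W_{\nu,\mu},$$
and only terms with $|\mu|\le C2^j$ are nonzero.

For these terms, $g_{\nu,\mu}$ has word length $O(j+1)$ in the finitely many elements $y\mapsto2y$ and $y\mapsto y+\partial_i$ of $\Delta$. So $\|\rho(g_{\nu,\mu})\|_{k+1}\le C\nu^C$. There are at most $C\nu^n$ terms. By Lemma~\ref{flows}(1) and (2), we conclude that $|\rho_*\Phi_\nu|_k\le C\nu^C$, with $C$ depending on $k$.
\end{proof}

\begin{thm}\label{delta}
The homomorphism $\rho:\Delta\to\Diff(N)$ extends to a continuous homomorphism $\bar\rho:\D\to\Diff(N)$.
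\end{thm}

\begin{proof}
Let $g\in\Delta$ be near the identity, and let $V_s$ be the time-dependent field which generates the geodesic isotopy $g^{[s]}$. Let $G_j$ be the second product in (E4), with $m=2^j$. The sequence $g^{-1}G_j$ is listed and rapid, so $\rho(G_j)\to\rho(g)$.

Now $\rho(G_j)$ is a product of $2^j$ diffeomorphisms $\exp(2^{-j}\rho_*V_s)$ with $s$ dyadic. By (E1), (E3) and Proposition~\ref{bounded},
$$e_k(\rho(g))\le C\sup_s|V_s|_{k'}$$
whenever the right side is small. The right side tends to $0$ as $g\to\id$ in $\D$. Hence $\rho$ is continuous. A continuous homomorphism from a dense subgroup into a Polish group extends continuously to the whole group.
\end{proof}

By continuity and density, $\Sigma(x)$ is the complement of the union of \emph{all} balls $B$ such that $\bar\rho(\D(B))$ fixes $x$. Consequently $\Sigma(\bar\rho(h)x)=h\Sigma(x)$ for every $h\in\D$.

\subsection{From $\Delta$ to $\Gamma$}

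\begin{thmA}
Every countable subgroup of $\Diff_0(M)$ is contained in a finitely generated simple superrigid subgroup.
\end{thmA}

\begin{proof}
The group $\Gamma$ of Proposition~\ref{gamma} is finitely generated and simple, and it contains the given subgroup. It is dense, so continuous extensions are unique. Let $\rho:\Gamma\to\Diff(N)$ be a homomorphism. If $\dim N=0$ then $\rho$ is trivial. Otherwise, let $\bar\rho$ be the extension of $\rho|_\Delta$ given by Theorem~\ref{delta}. We must show that $\rho=\bar\rho$ on $\Gamma$.

For $p\in M$ consider the Borel set $N_p=\{x\mid p\in\Sigma(x)\}$. Each point of $N$ lies in at most $\ell$ of these sets, so only countably many of them have positive volume. They are permuted transitively by $\bar\rho(\D)$. So all of them have volume zero.

Let $\gamma$ be one of the generators of $\Gamma$, with its finite set $P$, and put $\zeta=\bar\rho(\gamma)^{-1}\rho(\gamma)$. Since $\gamma\Delta_{M-P}\gamma^{-1}\subset\Delta$, the diffeomorphism $\zeta$ commutes with $\rho(\Delta_{M-P})$.

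For almost every $x$, the finite set $T=\Sigma(x)\cup\Sigma(\zeta x)$ misses $P$. Fix such an $x$, and a listed function $\phi$ equal to $0$ near $P$ and to $1$ near $T$. Let $V$ be a listed vector field. Then $\zeta$ preserves $\rho_*(\phi V)$, while $\rho_*((1-\phi)V)$ vanishes at $x$ and at $\zeta x$ by \eqref{local}. Hence $D\zeta$ takes $\rho_*V(x)$ to $\rho_*V(\zeta x)$. By continuity this holds for every $x$.

So $\zeta$ commutes with $\rho(\exp V)$ for all listed $V$. The elements $\exp V$ generate a normal subgroup of $\Delta$, hence all of $\Delta$. By density, $\zeta$ centralizes $\bar\rho(\D)$.

It follows that $g\mapsto\bar\rho(g)^{-1}\rho(g)$ is a homomorphism from $\Gamma$ to the centralizer of $\bar\rho(\D)$. It is trivial on $\Delta$. Since $\Gamma$ is simple, it is trivial.
\end{proof}

\begin{rmk}
The order of the quantifiers matters. Theorem~\ref{rapid} for \emph{all} rapid sequences would give continuity at once, since every sequence tending to the identity has a rapid subsequence. A countable group can only be prepared for countably many sequences. Proposition~\ref{bounded} shows that these are enough.
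\end{rmk}

\subsection{Applications}

\begin{proof}[Proof of Corollary B]
A nontrivial action of $\Gamma$ extends to a nontrivial continuous action of $\D$, which is faithful because $\D$ is simple. So (1) implies (3). Clearly (3) implies (2), and (2) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $E$ be the bundle. Apply Theorem A to the closed manifold $\mathbb P(E\oplus\R)$. The vector bundle automorphisms of $E$ form a closed subgroup of its diffeomorphism group. Since $\Gamma$ is dense in $\D$, the extension takes values in this subgroup.
\end{proof}

\begin{proof}[Proof of Corollary D]
For (1), compose the flow with the injective continuous homomorphism $\bar\rho$, and apply the Bochner--Montgomery theorem.

For (2), we use Thurston's stability theorem \cite{Th1}: a finitely generated perfect group of $C^1$ diffeomorphisms of a connected manifold, fixing a point with trivial derivative, is trivial. If $\Sigma(x)$ were empty, then by \eqref{local} and density $\Gamma$ would fix $x$ with trivial derivative. So $|\Sigma(x)|\ge1$.

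By Lemma~\ref{flows} and Proposition~\ref{bounded}, $\rho_*$ extends to a continuous linear map on all vector fields, with $\bar\rho(\exp V)=\exp\rho_*V$. If $\rho_*V(x)=0$, the flow of $V$ preserves the finite set $\Sigma(x)$, so $V$ vanishes on it. Thus a subspace of $T_xN$ maps onto $\bigoplus_{p\in\Sigma(x)}T_pM$. This gives the upper bound.

For (3), suppose $x_j\to x$ and the sets $\Sigma(x_j)$ converge to a point $p$. For a ball $B$ whose closure misses $p$, the group $\bar\rho(\D(B))$ fixes $x_j$ for large $j$, and hence fixes $x$. So $\Sigma(x)=\{p\}$. It follows that the points with one-point support form a closed invariant set, on which $\Sigma$ is continuous. This set maps onto $M$, because any finite subset of $M$ can be pushed towards any point by elements of $\D$.

For (4), let $B$ be a listed ball with attached translation $t$, and let $O_B$ be the open set of points whose support meets $B$. Each point of $N$ lies in at most $\ell$ of the sets $\rho(t^l)O_B$. So $O_B$ is null for every invariant probability measure. But finitely many sets $O_B$ cover $N$.
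\end{proof}

\subsection{Smoothness and finiteness issues}

Infinite differentiability of the action is used essentially in Theorem~\ref{rapid}. There the loss from conjugating by $t^l$ is a power of $j$ over which we have no control, and it is absorbed by Taylor's theorem to arbitrary order. By contrast, the estimates of \S3 involve only two derivatives.

\begin{qn}
Does every $C^2$ action of $\Gamma$ on a closed manifold extend to a continuous action of $\Diff_0(M)$?
\end{qn}

The rotation numbers in \cite{Cal} are forced by finitely \emph{presented} groups. Our proof uses infinitely many relations, and we make no claim that $\Gamma$ is finitely presented. Most countable subgroups cannot lie in a finitely presented group at all, since there are uncountably many isomorphism types of finitely generated ones \cite{KK}. This leaves open the existence of a single example.

\begin{qn}
Does $\Diff_0(M)$ have a finitely presented superrigid subgroup, even for $M=S^1$?
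\end{qn}

\end{document}
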